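\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\hk}{{\cal HK}}
\newcommand{\fhat}{{\widehat f}}
\newcommand{\finv}{({\widehat f}\,)^{\vee}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\newcommand{\qed}{\mbox{$\quad\blacksquare$}}
\newcommand{\pf}{\noindent{\bf Proof:} }
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{defn}[theorem]{Definition}
\begin{document}
\begin{center}
{\large\bf Exceptional sets for inversion of\\ Henstock--Kurzweil Fourier transforms}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

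{\footnotesize
\noindent
{\bf Abstract:} We determine the sets on which a conditionally convergent Fourier
transform may diverge without loss of the inversion formula. For locally
Henstock--Kurzweil integrable transforms they are the sets with no perfect subset.
For locally Lebesgue integrable transforms they are the sets containing no compact
set of multiplicity. The sets are arbitrary, and principal values are allowed.
As a consequence, the interior problem for trigonometric series has a positive
answer, the de la Vall\'ee-Poussin theorem holds outside every set of uniqueness,
and countable unions of $G_\delta$ sets of uniqueness are sets of uniqueness.
An appendix proves the maximal inequality on which these results rest.\\
{\bf 2020 subject classification:} 42A38, 42A63, 26A39
}

\section{Introduction}
Let $\hk_{loc}$ be the complex-valued functions that are Henstock--Kurzweil
integrable over every compact interval. For $f\in\hk_{loc}$ put
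$$
\fhat(s)=\lim_{R\to\infty}\int_{-R}^R e^{-isx}f(x)\,dx,\qquad
f^\vee(x)=\frac{1}{2\pi}\fhat(-x).
$$
We say a transform exists {\it in} $\hk$ if its integrand is Henstock--Kurzweil
integrable over $\R$, that is, if the two limits of integration can be sent to
infinity independently. Our positive results need only principal values, while in
our counterexamples the transforms exist in $\hk$.

The main theorem of Talvila \cite[Theorem 18]{talvila} asserts that $f=\finv$
almost everywhere whenever both transforms exist almost everywhere in $\hk$.
In this generality the assertion is false. Menshov's null series has an analogue
for integrals (Example~\ref{exM}), and this contradicts the theorem, the Parseval
relation used to prove it, and its uniqueness corollary. The set on which $\fhat$
diverges must therefore be restricted. We prove the inversion theorem under the
best possible restriction.

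Offord \cite{offord} recovered $f$ from an everywhere convergent transform when
$f$ and $\fhat$ are locally Lebesgue integrable. Sworowska \cite{sworowska}
generalised this using the approximate symmetric integral. For trigonometric
series with a Lebesgue integrable sum, de la Vall\'ee-Poussin allowed a countable
exceptional set, Privalov a closed set of uniqueness (see
\cite[Chapter XIV]{bary}), and Kholshchevnikova \cite{khol} unions of $H$-sets.
General sets of uniqueness are much less well understood. The {\it interior
problem} asks whether a Borel set is a set of uniqueness when all its closed
subsets are. The {\it union problem} asks whether the union of two Borel sets of
uniqueness is one. To our knowledge both have been open, even for $G_\delta$ sets.
See \cite{kechris,KL}.

Theorem~\ref{inversion} is the inversion theorem. It imposes conditions only on
the set where the partial integrals are unbounded, and it recovers $f$ by
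summability whether or not $\finv$ exists. Theorem~\ref{sharp} shows that it is
sharp. An arbitrary set $E$ is a permissible exceptional set if and only if it
has no perfect subset. If $\fhat$ is required to be locally Lebesgue integrable,
$E$ is permissible if and only if it contains no compact set of multiplicity.
That countable sets are permissible is to be expected from the classical theory.
The new points are that every perfect set fails in the first case
(Example~\ref{exP}) and that compact sets are the only obstruction in the second.
Corollary~\ref{series} solves the interior problem, and the union problem for
$G_\delta$ sets. We do not settle the union problem for general Borel sets.
The main tool is Lemma~\ref{maximal} in the Appendix.

The notation is as follows. Perfect sets are nonempty, $|Y|$ is Lebesgue measure,
and $C$ is a constant that can change from line to line. The Alexiewicz norm on an
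interval $I$ is $\|f\|_I=\sup_{[a,b]\subset I}|\int_a^bf|$, with no subscript if
$I=\R$. Write $e_\xi(s)=e^{i\xi s}$ and
$$
f_s(x)=e^{-isx}f(x),\qquad f^*(s)=\sup_{R>0}\left|\int_{-R}^Rf_s\right|,\qquad
N_f=\{s:f^*(s)=\infty\}.
$$
The function $f^*$ is lower semicontinuous, so $N_f$ is a $G_\delta$ set. At its
points $\fhat$ does not exist. Integration by parts (compare
\cite[Lemma 24]{talvila}) gives, for $g\in C^1$,
\begin{equation}\label{prod}
\|fg\|_I\leq\|f\|_I\Big(\sup_I|g|+\int_I|g'|\Big),\qquad
\|f_t\|_I\leq(1+|s-t||I|)\|f_s\|_I.
\end{equation}
Test functions are smooth with compact support. Fix an even test function
$\rho\geq0$ with integral $1$ and support in $[-1/8,1/8]$, and let
$\rho_r(s)=\rho(s/r)/r$. We also need two classical properties of the
Denjoy--Perron integral, which is the same as the Henstock--Kurzweil integral
\cite[Chapter VIII, \S\S1 and 5]{saks}.

\begin{theorem}\label{denjoy}
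Let $g\in\hk_{loc}$ and let $F\neq\emptyset$ be closed. Given a bounded interval
$(\alpha,\beta)$, let $I_k$ be the components of $(\alpha,\beta)\setminus F$.
\begin{enumerate}
\item[{\rm (a)}] There is an interval $(\alpha,\beta)$ meeting $F$ for which
$\sum\|g\|_{I_k}<\infty$.
\item[{\rm (b)}] If $F\subset[\alpha,\beta]$, $g\in L^1(F)$ and
$\sum\|g\|_{I_k}<\infty$ then $\int_\alpha^\beta g=\int_Fg+\sum\int_{I_k}g$.
\end{enumerate}
\end{theorem}

\section{Basic properties}
For a distribution $T$ of compact support let
$\|T\|_*=\sup_\xi|\pair{T}{e_\xi}|$. Call $T$ a {\it pseudofunction} if
$\pair{T}{e_\xi}\to0$ as $|\xi|\to\infty$. For a test function $\psi$,
\begin{equation}\label{mult}
\pair{\psi T}{e_\xi}=\frac1{2\pi}\int_{-\infty}^\infty\widehat\psi(x)
\pair{T}{e_{x+\xi}}\,dx.
\end{equation}
So multiplication by $\psi$ is bounded for $\|\cdot\|_*$ and preserves
pseudofunctions. A {\it compact $M$-set}, or compact set of multiplicity, is a
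compact set containing the support of a nonzero pseudofunction. Compact sets of
positive measure are examples, by the Riemann--Lebesgue lemma.

Call $f$ {\it Hermitian} if $f(-x)=\overline{f(x)}$. In this case $\re f_s$ is even
and $\int_{-R}^Rf_s=2\int_0^R\re f_s$, so $\|\re f_s\|\leq f^*(s)$. Every $f$ can be
written $g+ih$ with $g$ and $h$ Hermitian, and then $\int_{-R}^Rg_s$ and
$\int_{-R}^Rh_s$ are the real and imaginary parts of $\int_{-R}^Rf_s$. Thus
principal values control only real parts. Some control of imaginary parts can be
recovered by comparing two values of $s$.

\begin{lemma}\label{sine}
If $|\sin((s-t)x)|\geq\delta>0$ on an interval $I$ then
$$\|f_s\|_I\leq7\delta^{-1}\max(\|\re f_s\|_I,\|\re f_t\|_I).$$
\end{lemma}

\pf With $\theta=(s-t)x$ we have $\im f_s=\cot\theta\,\re f_s-\csc\theta\,\re f_t$.
On $I$ each coefficient is bounded by $1/\delta$ and has variation at most
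$2/\delta$. Apply \eqref{prod}.\qed

The next two propositions are forms of the Cantor--Lebesgue theorem and of
Riemann's localisation principle. Compare \cite[Chapters IX and XVI]{zygmund}.

\begin{prop}\label{CL}
Suppose $\fhat$ exists on a set of positive measure. Then
$\|f_s\|_{[\xi,\xi+1]}\to0$ as $|\xi|\to\infty$, uniformly for bounded $s$. The formula
$\pair{S_f}{\psi}=\int_{-\infty}^\infty f\widehat\psi$ defines a distribution, and
$\psi S_f$ is a pseudofunction for every test function $\psi$.
\end{prop}

\pf We can take $f$ Hermitian. By Egorov's theorem there is a set $F$ of positive
measure and diameter at most $1$ on which $\|\re f_s\|_{[\xi,\xi+1]}\to0$ uniformly.
Fix $s\in F$. The mean of $\sin^2((s-t)\xi)$ over $t\in F$ tends to $1/2$. Hence for
each large $|\xi|$ some $t\in F$ has $|\sin((s-t)x)|\geq1/4$ on $[\xi,\xi+1/4]$.
Lemma~\ref{sine} and \eqref{prod} give the first claim. The others follow by
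applying \eqref{prod} on unit intervals to
$\pair{S_f}{\psi e_\xi}=\int f(x)\widehat\psi(x-\xi)\,dx$.\qed

\begin{prop}\label{local}
Let $T$ be a pseudofunction and $f(x)=\pair{T}{e_x}/2\pi$. If $T$ equals a smooth
function $g$ near $s_0$ then $\fhat(s_0)$ exists in $\hk$ and equals $g(s_0)$.
\end{prop}

\pf This is classical when $T$ is a test function, so we can assume $T=0$ near
$s_0$. Then $T_1=T/(2\pi i(s-s_0))$ is a pseudofunction, and
$\int_a^bf_{s_0}=e^{-is_0b}\pair{T_1}{e_b}-e^{-is_0a}\pair{T_1}{e_a}$. This tends to
$0$ as $a\to-\infty$ and $b\to\infty$.\qed

Finally, suppose $g\in\hk_{loc}$ and $\sigma(R)=\int_{-R}^Rg\to\ell$. If $\Theta$ is an
even Schwartz function with $\Theta(0)=1$ then, as $y\to0^+$,
\begin{equation}\label{regular}
\lim_{R\to\infty}\int_{-R}^R\Theta(yx)g(x)\,dx
=-\int_0^\infty\Theta'(v)\sigma(v/y)\,dv\to\ell.
\end{equation}

\section{Removable sets}
\begin{defn}[Removable set]
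A compact set $F$ is removable for a pseudofunction $T$ if for each $\eta>0$ there
is a test function $\phi$, equal to $1$ near $F$, with $\|\phi T\|_*<\eta$.
\end{defn}

The following is essentially the calibration theorem of Kechris and Louveau
\cite{KL} and of Debs and Saint Raymond \cite{DSR}.

\begin{prop}\label{remove}
Let $T$ be a nonzero pseudofunction.
\begin{enumerate}
\item[{\rm (a)}] A compact set that is not an $M$-set is removable for $T$. In
particular, points are removable.
\item[{\rm (b)}] If $F_1,F_2,\ldots$ are removable for $T$ then
$\supp T\setminus\bigcup F_n$ contains a compact $M$-set.
\end{enumerate}
\end{prop}

\pf (a) Call the set $F$. Let $\nu$ be a finite measure annihilating
$\xi\mapsto\pair{\psi T}{e_\xi}$ for all test functions $\psi$ vanishing near $F$.
Then $\psi\mapsto\int\pair{T}{\psi e_\xi}\,d\nu(\xi)$ is a pseudofunction supported
in $F$, so it is $0$. Hence $\nu$ annihilates $\xi\mapsto\pair{T}{e_\xi}$. The
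Hahn--Banach theorem in $C_0(\R)$ now gives $\psi$ vanishing near $F$ with
$\|T-\psi T\|_*<\eta$. Take $\phi=\chi-\psi$, where $\chi$ is a test function equal
to $1$ near $F\cup\supp T$. A point is not an $M$-set because a nonzero polynomial
does not tend to $0$.

(b) Let $T_0=T$ and $T_n=(1-\phi_n)T_{n-1}$, with $\phi_n=1$ near $F_n$. By
\eqref{mult}, $\|\phi_nT_{n-1}\|_*\leq C_n\|\phi_nT\|_*$, where $C_n$ depends only on
$\phi_1,\ldots,\phi_{n-1}$. So we can arrange $\|T_n-T_{n-1}\|_*<3^{-n}\|T\|_*$. The
limit is a nonzero pseudofunction whose support lies in $\supp T$ and misses
every $F_n$.\qed

The sets we have to remove may well be $M$-sets. All we know is that $f^*$ is
bounded on them. This is where the maximal inequality is used.

\begin{prop}\label{cutoff}
Suppose $\fhat$ exists almost everywhere and $f^*$ is bounded on a perfect set $F$
of diameter at most $1$. There are test functions $\phi_\epsilon$ $(0<\epsilon<1)$
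with the following properties.
\begin{enumerate}
\item[{\rm (a)}] $0\leq\phi_\epsilon\leq1$, $\phi_\epsilon=1$ near $F$,
$\phi_\epsilon(s)=0$ if $\dist(s,F)\geq\epsilon$, and $\phi_\epsilon$ has variation at
most $2$ on each component of $\R\setminus F$.
\item[{\rm (b)}] $\sup_\epsilon\|\phi_\epsilon S_f\|_*<\infty$.
\item[{\rm (c)}] $\pair{S_f}{\phi_\epsilon\psi}\to\int_F\fhat\psi$ as $\epsilon\to0$, for
each test function $\psi$.
\end{enumerate}
\end{prop}

\pf Delete from the convex hull of $F$ the gaps of $F$ of length at least
$\epsilon$. Finitely many closed intervals $L$ remain. Their endpoints are in $F$,
and none is a point since $F$ is perfect. Let $r_L$ be the largest number
$2^{-k}\epsilon$ ($k\geq0$) not exceeding $|L|$. Put
$$
L^*=L+[-r_L/4,r_L/4],\qquad \Omega=\bigcup L^*,\qquad
\phi_\epsilon=\sum_L\chi_{L^*}\ast\rho_{r_L}.
$$
The summands have disjoint supports and (a) holds.

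For (b) and (c) we can take $f$ Hermitian. By Proposition~\ref{CL} we can also
scale $f$ so that $\|\re f_s\|\leq1$ and $\|f_s\|_I\leq1$ for $s\in F$ and $|I|\leq1$.
Given $\xi\in\R$,
\begin{equation}\label{rep}
\pair{S_f}{\phi_\epsilon e_\xi}=\int_\Omega e^{iu\xi}a(u)\,du,\qquad
a(u)=\int_{-\infty}^\infty f_u(x)\widehat\rho(r_L(x-\xi))\,dx\quad(u\in L^*).
\end{equation}
We claim that, with $C$ independent of $\epsilon$ and $\xi$,
\begin{equation}\label{ui}
\int_Y|a|\leq C|Y|^{1/12}\quad\text{for measurable }Y\subset\Omega.
\end{equation}

Fix $r=2^{-k}\epsilon$ and let $\Omega_k$ be the union of the $L^*$ with $r_L=r$.
There are at most $2/\epsilon$ intervals $L$, so $|\Omega_k|\leq C2^{-k}$. By a
{\it pair} we mean two points of $F$ whose distance is in $[r,2r]$. Each
$u\in\Omega_k$ is within $3r$ of a pair. Indeed, for $k\geq1$ the endpoints of $L$
form a pair, and for $k=0$ we have $|L|\geq r$ while all gaps of $F$ in $L$ are
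shorter than $r$. Let $X$ be the union of a maximal family of pairs at mutual
distances at least $r$. Each $u\in\Omega_k$ is then within $6r$ of a nearest point
$s(u)\in X$. With $B_j=\xi+[j/r,(j+1)/r]$, \eqref{prod} gives
$$
|a(u)|\leq C\sum_{j\in\Z}(1+j^2)^{-1}\|f_{s(u)}\|_{B_j}.
$$
Apply Lemma~\ref{maximal} to $f\chi_{B_j}$, with $r$ in place of $\epsilon$. The set of
$u\in\Omega_k$ with $\|f_{s(u)}\|_{B_j}>\lambda$ has measure at most
$C\lambda^{-6/5}$. Integrating in $\lambda$ and summing over $j$,
$$
\int_{Y\cap\Omega_k}|a|\leq C|Y\cap\Omega_k|^{1/6}\leq C|Y|^{1/12}2^{-k/12}.
$$
This proves \eqref{ui}, and with it (b).

Now fix $\xi$. If $u\in F$ and $\fhat(u)$ exists then
$\int_{\xi-R}^{\xi+R}f_u\to\fhat(u)$, by Proposition~\ref{CL}. So $a(u)\to\fhat(u)$ as
$\epsilon\to0$, by \eqref{regular}. Also, $|\Omega\setminus F|\to0$. From \eqref{rep},
\eqref{ui} and Vitali's convergence theorem,
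$\pair{S_f}{\phi_\epsilon e_\xi}\to\int_F\fhat e_\xi$. Part (c) follows from (b),
\eqref{mult} and dominated convergence.\qed

\section{Inversion}
When $\fhat$ exists almost everywhere, let $\Sigma_f$ be the closed set of points
that have no neighbourhood on which $\fhat$ is Lebesgue integrable. Note that
$\fhat\in\hk_{loc}$ is necessary for $\finv$ to exist at even one point.

\begin{theorem}[Inversion]\label{inversion}
Let $f\in\hk_{loc}$. Suppose $\fhat$ exists almost everywhere and
$\fhat\in\hk_{loc}$. Suppose $N_f$ contains no compact $M$-set and $N_f\cap\Sigma_f$
is countable. Then
\begin{equation}\label{parseval}
\int_{-\infty}^\infty f\widehat\psi=\int_{-\infty}^\infty\fhat\psi
\end{equation}
for every test function $\psi$. Let $x_0$ be a point where the indefinite integral
of $f$ has derivative $f(x_0)$, as is the case almost everywhere. For each test
function $\Theta$ with $\Theta(0)=1$,
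\begin{equation}\label{sum}
\frac1{2\pi}\int_{-\infty}^\infty\Theta(ys)e^{isx}\fhat(s)\,ds\to f(x_0)
\end{equation}
as $y\to0^+$ with $|x-x_0|/y$ bounded. If $\finv(x_0)$ exists, it equals $f(x_0)$.
\end{theorem}

\pf By \eqref{prod}, integration against $\fhat$ is a distribution. Let
$T=S_f-\fhat$ and $P=\supp T$. There are three things to show.
\begin{enumerate}
\item[I.] $P\subset\Sigma_f$.
\item[II.] $P$ is empty, which is \eqref{parseval}.
\item[III.] The pointwise statements follow from \eqref{parseval}.
\end{enumerate}

I. Let $I$ be a compact interval with $|I|\leq1$ and $\fhat\in L^1(I)$. Let $\psi$ be
a test function supported in $I$. Then $\psi T$ is a pseudofunction. By the
Cantor--Bendixson theorem, applied to the compact sets $\{s\in I:f^*(s)\leq n\}$,
the set $I\setminus N_f$ is a countable union of points and of perfect sets on
which $f^*$ is bounded. Let $F$ be one of these perfect sets and take
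$\phi_\epsilon$ from Proposition~\ref{cutoff}. The functions
$$
\xi\mapsto\pair{\phi_\epsilon\psi T}{e_\xi}
=\pair{S_f}{\phi_\epsilon\psi e_\xi}-\int_I\fhat\phi_\epsilon\psi e_\xi
$$
are bounded in $C_0(\R)$. They tend to $0$ pointwise, since both terms tend to
$\int_F\fhat\psi e_\xi$. Hence they tend to $0$ weakly along $\epsilon=1/n$. By Mazur's
theorem they have convex combinations of arbitrarily small norm. A convex
combination of the $\phi_\epsilon$ equals $1$ near $F$, so $F$ is removable for
$\psi T$. If $\psi T\neq0$, Proposition~\ref{remove} gives a compact $M$-set in $N_f$.
Therefore $\psi T=0$.

II. Given $s_0\in\R$ and a test function $\psi$, let
$\psi_\epsilon(s)=\psi((s-s_0)/\epsilon)$. As $\epsilon\to0$ we have
$\int\fhat\psi_\epsilon\to0$, by \eqref{prod} and continuity of the indefinite
integral. And $\pair{S_f}{\psi_\epsilon}\to0$ by \eqref{mult}, since $S_f$ is a
pseudofunction near $s_0$ and
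$|\widehat{\psi_\epsilon}(x)|=\epsilon|\widehat\psi(\epsilon x)|$. So, near $s_0$, $T$ is
not a nonzero combination of the Dirac measure at $s_0$ and its derivatives.
Thus $P$ has no isolated points.

Suppose $P\neq\emptyset$. By I, $P\cap N_f$ is countable. Baire's theorem, followed by
Theorem~\ref{denjoy}(a), gives an interval $(\alpha,\beta)$ of length at most $1$
meeting $P$ such that $f^*$ is bounded on the perfect set
$F=\overline{P\cap(\alpha,\beta)}$ and $\sum\|\fhat\,\|_{I_k}<\infty$. Here the $I_k$ are
the components of $(\alpha,\beta)\setminus F$. Let $\psi$ be a test function supported
in $(\alpha,\beta)$ and take $\phi_\epsilon$ from Proposition~\ref{cutoff}. By
\eqref{prod}, $\|\fhat\phi_\epsilon\psi\|_{I_k}\leq C\|\fhat\,\|_{I_k}$ with $C$
independent of $k$ and $\epsilon$. Since $(1-\phi_\epsilon)\psi$ vanishes near $P$,
Theorem~\ref{denjoy}(b) gives
$$
\pair{T}{\psi}=\pair{T}{\phi_\epsilon\psi}
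=\left[\pair{S_f}{\phi_\epsilon\psi}-\int_F\fhat\psi\right]
-\sum_k\int_{I_k}\fhat\phi_\epsilon\psi.
$$
The bracket tends to $0$. So does each term of the sum, because on $I_k$ the
function $\phi_\epsilon$ has variation at most $2$ and vanishes except within
$\epsilon$ of the endpoints. By dominated convergence, $\pair{T}{\psi}=0$. This
contradicts the fact that $(\alpha,\beta)$ meets $P$.

III. Let $H(t)=\int_{x_0}^t(f-f(x_0))$. The quotient $H(t)/(t-x_0)$ tends to $0$ at
$x_0$ and is bounded on $\R$, by Proposition~\ref{CL}. Using \eqref{parseval} and
$\int\widehat\Theta=2\pi$, the left side of \eqref{sum} is
$$
\frac1{2\pi y}\int_{-\infty}^\infty\widehat\Theta\Big(\frac{t-x}y\Big)f(t)\,dt
=f(x_0)-\frac1{2\pi}\int_{-\infty}^\infty\widehat\Theta\,'(v)\frac{H(x+yv)}y\,dv.
$$
The last integral tends to $0$ by dominated convergence. If $\finv(x_0)$ exists,
take $\Theta$ even and $x=x_0$, and apply \eqref{regular}.\qed

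\begin{corollary}
If $\fhat=0$ outside a set that contains no compact $M$-set then $f=0$ almost
everywhere.
\end{corollary}

\pf The set where $\fhat$ fails to exist or is nonzero is Borel and contains no
compact set of positive measure. So it is null and Theorem~\ref{inversion}
applies.\qed

Now consider series $\sum_{n\in\Z}c_ne^{-ins}$, with symmetric partial sums. Subsets of
the circle are identified with $2\pi$-periodic subsets of $\R$. A {\it set of
uniqueness} is a set outside which only the zero series converges to $0$.

\begin{corollary}\label{series}
\begin{enumerate}
\item[{\rm (a)}] A subset of the circle is a set of uniqueness if and only if all
its closed subsets are.
\item[{\rm (b)}] If a trigonometric series converges outside a set of uniqueness to
a finite Lebesgue integrable function $g$ then it is the Fourier series of $g$.
\item[{\rm (c)}] A countable union of $G_\delta$ sets of uniqueness is a set of
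uniqueness. So is the union of two sets of uniqueness, one of which is $G_\delta$.
\end{enumerate}
\end{corollary}

\pf A closed subset of the circle fails to be a set of uniqueness exactly when it
supports a nonzero distribution whose Fourier coefficients tend to $0$
\cite[Chapter II]{KL}. We pass between the circle and the line by multiplying by a
test function of small support and by periodising. Thus all closed subsets of $E$
are sets of uniqueness if and only if $E$ contains no compact $M$-set.

Suppose this holds and $\sum c_ne^{-ins}=g(s)$ outside $E$, with $g$ finite and
integrable. Measurable subsets of $E$ are null, so the series converges to $g$
almost everywhere and $c_n\to0$. Let $f=c_n$ on $[n-1/2,n+1/2)$ and
$w(s)=2\sin(s/2)/s$. Then $\fhat=wg$ outside $E$, while $S_f=w\sum c_ne^{-ins}$ as a
distribution. By \eqref{parseval}, $\sum c_ne^{-ins}=g$ as distributions on
$(-2\pi,2\pi)$, where $w\neq0$. This proves (b), and taking $g=0$ proves (a).

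For (c) we argue as in \cite{KL}. Let $P$ be a compact $M$-set and $G$ a $G_\delta$
set of uniqueness. Write $P\setminus G=\bigcup F_n$ with $F_n$ compact. Some $F_n$ is
an $M$-set, or else Proposition~\ref{remove} would give a compact $M$-set in $G$.
With (a), this proves the second claim. Given $G_\delta$ sets of uniqueness
$G_1,G_2,\ldots$, repetition gives compact $M$-sets
$P\supset P_1\supset P_2\supset\cdots$ with $P_n\cap G_n=\emptyset$. Their
intersection is nonempty, so $P\not\subset\bigcup G_n$. Apply (a) again.\qed

Two examples show that neither condition on $N_f$ in Theorem~\ref{inversion} can be
relaxed. In both we use the following observation. If $T\neq0$ has compact support
then $z\mapsto\pair{T}{e_z}$ is entire and has countably many zeros. Replacing $T$
by $e^{cs}T$ for a suitable real $c$, we can assume there are no real zeros.

\begin{example}\label{exM}
{\rm
{\it For each compact $M$-set $P$ there is a smooth function $f$ with no zeros such
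that $\fhat$ exists in $\hk$ and is $0$ outside a compact null subset of $P$.}

Menshov \cite{menshov} found a probability measure $\mu$ with compact null support
that is a pseudofunction. If $|P|>0$ then, by Fubini's theorem, some translate of
$\mu$ gives $P$ positive mass. Its restriction to $P$ is a pseudofunction, since
test functions are dense in $L^1$ of that measure. So in every case $P$ supports
a nonzero pseudofunction $T$ with null support. Use the observation above and
Proposition~\ref{local}.

The real-valued function $f(x)=\int\cos(sx)\,d\mu(s)$ likewise has $\fhat=0$ almost
everywhere, although $f(0)=1$. It is a counterexample to Proposition~16,
Theorem~18 and Corollary~21 of \cite{talvila}.\qed
}
\end{example}

\begin{example}\label{exP}
{\rm
{\it For each perfect set $P$ there is a smooth $f$ such that $\fhat$ exists in $\hk$
and is smooth outside a compact null set $Q\subset P$, $\finv$ exists in $\hk$ on
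$\R$, and $\finv(x)\neq f(x)$ for every $x$.}

By Mycielski's theorem \cite{mycielski}, $P$ contains a Cantor set $Q$ that is
linearly independent over the rationals. For $t\neq0$ the set $Q\cap(Q-t)$ has at
most one point. In particular, $|Q|=0$. Let $\mu$ be an atomless probability measure
on $Q$ such that $\pair{\mu}{e_x}$ has no real zeros.

First we approximate $\mu$ by measures that avoid $Q$. Given $n\geq1$, write $\mu$ as
a finite convex combination $\sum a_j\mu_j$ of atomless probability measures on
subsets of $Q$ of diameter at most $8^{-n}$. Let $\tilde\mu_j$ be the reflection of
$\mu_j$, let $\delta_0$ be the Dirac measure, and put
$$
\sigma_j=\delta_0-(\delta_0-\mu_j\ast\tilde\mu_j)^{\ast4^n},\qquad
\nu_n=\sum_ja_j\,\mu_j\ast\sigma_j.
$$
Then $\|\mu-\nu_n\|_*\leq\max_{0\leq t\leq1}t(1-t^2)^{4^n}\leq2^{-n}$, and $\nu_n$ is
supported within $2^{-n}$ of $Q$. The $\sigma_j$ and $\nu_n$ have no atoms, and
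$|\nu_n|(Q)\leq\sum a_j\int\mu_j(Q-t)\,d|\sigma_j|(t)=0$. Discard the part of $\nu_n$
in a small neighbourhood of $Q$. We now have $\|\mu-\nu_n\|_*\leq2^{1-n}$, and
$2d_n\leq\dist(s,Q)\leq2^{-n}$ on $\supp\nu_n$ for some $0<d_n<2^{-n}$.

The function $H_n(s)=\nu_n((-\infty,s])$ is uniformly continuous. So we can choose
$r_n\downarrow0$, with $r_n\leq d_n$, such that
$G_n=H_n\ast(\rho_{r_{n+1}}-\rho_{r_n})$ satisfies $|G_n|\leq2^{-n}d_n^2$. Each $G_n$
is a test function supported where $d_n\leq\dist(s,Q)\leq2^{1-n}$. Hence
$G=\sum G_n$ has compact support, is smooth outside $Q$, and satisfies
$|G(s)|\leq\dist(s,Q)^2$. It is therefore differentiable everywhere. So $G'$ is
Henstock--Kurzweil integrable and represents the distributional derivative of $G$.
Now
$$
T:=\mu-G'=\mu\ast\rho_{r_1}+\sum_{n=1}^\infty(\mu-\nu_n)\ast(\rho_{r_{n+1}}-\rho_{r_n}).
$$
This series of test functions converges in $\|\cdot\|_*$, so $T$ is a
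pseudofunction. Let $f(x)=\pair{T}{e_x}/2\pi$. By Proposition~\ref{local},
$\fhat=-G'$ outside $Q$. As $G'$ has compact support, $\finv$ exists in $\hk$ on $\R$,
and $f(x)-\finv(x)=\pair{\mu}{e_x}/2\pi\neq0$.\qed
}
\end{example}

\begin{theorem}[Exceptional sets]\label{sharp}
Let $E\subset\R$ be arbitrary and let $\Sigma\subset\R$ be closed. The following are
equivalent, whether transforms are taken in $\hk$ or as principal values.
\begin{enumerate}
\item[{\rm (a)}] We have $f=\finv$ almost everywhere whenever $\fhat$ and $\finv$
exist almost everywhere, $\fhat$ exists at each point outside $E$, and
$\Sigma_f\subset\Sigma$.
\item[{\rm (b)}] $E$ contains no compact $M$-set and $E\cap\Sigma$ contains no
perfect set.
\end{enumerate}
\end{theorem}

\pf Assume (b) and let $f$ be as in (a). Then $N_f\subset E$. The $G_\delta$ set
$N_f\cap\Sigma_f$ has no perfect subset, so it is countable and
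Theorem~\ref{inversion} applies. If (b) fails, use Example~\ref{exM} or
Example~\ref{exP}.\qed

Compact $M$-sets are uncountable, by Proposition~\ref{remove}. So the choices
$\Sigma=\R$ and $\Sigma=\emptyset$ give the two characterisations stated in the
Introduction.

\section{Appendix}
The following inequality bounds $\|f_s\|$ at most points of a set on which
$\|\re f_s\|$ is bounded. All constants in this section are absolute.

\begin{lemma}\label{maximal}
Let $X\subset\R$ be a finite set of diameter at most $1$ such that
$\epsilon\leq\dist(s,X\setminus\{s\})\leq2\epsilon$ for each $s\in X$. Let
$f\in\hk_{loc}$ vanish outside a compact interval $B$ of length $1/\epsilon$. Suppose
$\|\re f_s\|\leq1$ and $\|f_s\|_I\leq1$ whenever $s\in X$ and $|I|\leq1$. Then, for
$\lambda>0$,
$$\epsilon\,\#\{s\in X:\|f_s\|>\lambda\}\leq C\lambda^{-6/5}.$$
\end{lemma}

The proof takes up the rest of the paper. Since $\epsilon\,\#X\leq2$, we can assume
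$\lambda$ is large. Define $K$, $A$, $\delta$ and $D$ by
$$
\lambda=K^{20},\qquad K=A^{18},\qquad\delta=\frac1{24K},\qquad
D(s,r)=\sup_{|I|\leq1/r}\|f_s\|_I.
$$
For $s\in X$ we have $D(s,1)\leq1$ and $D(s,\epsilon)=\|f_s\|$. We follow $D(s,r)$ as $r$
decreases. For $r'\leq r$,
\begin{equation}\label{D}
D(s,r)\leq D(s,r')\leq\lceil r/r'\rceil D(s,r),\qquad
D(t,r)\leq2D(s,r)\ \text{ if }|s-t|\leq r.
\end{equation}
Across a long range of scales in which $X$ has no new points, the factor $r/r'$
will be improved to its square root (Lemma~\ref{root}). Across the other scales
there is little growth at most points (Lemma~\ref{cluster}).

\begin{lemma}\label{root}
If $s,t\in X$ and $0<d=|s-t|\leq r$ then $D(s,d)\leq28\sqrt{r/d}\,(1+D(s,r))$.
\end{lemma}

\pf Let $\theta=\sqrt{d/r}$. The set $\{x:\dist(xd,\pi\Z)<\theta\}$ consists of
intervals of length $2\theta/d$ that are more than $1/d$ apart. So an interval of
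length $1/d$ splits into at most three pieces. One lies in this set and contributes
at most $\lceil2\theta r/d\rceil D(s,r)\leq3D(s,r)/\theta$. On the others
$|\sin(xd)|\geq\theta/2$, and each contributes at most $14/\theta$ by
Lemma~\ref{sine}.\qed

For nonempty $Q\subset X$ let $d(Q)$ be its diameter and
$\gamma(Q)=\dist(Q,X\setminus Q)$, with $\gamma(X)=1$. Call $Q$ a {\it cluster} if
$Q=X$ or $\gamma(Q)\geq Kd(Q)$. Singletons are clusters; the others are called
{\it nontrivial}. A cluster consists of consecutive points of $X$, and two clusters
that meet are nested. Hence a nontrivial cluster is partitioned by its maximal
proper subclusters, its {\it children}. Count generations from $X$, which has
generation $0$. For nontrivial $Q$ put
$$
W(Q)=\prod_{Q^*\supset Q}\gamma(Q^*)/d(Q^*),
$$
the product being over all clusters containing $Q$, including $Q$. In generation
$j$ we have $W(Q)\geq K^j$. The children $Q'$ of $Q$ satisfy
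$\sum\gamma(Q')\leq2d(Q)$, since each gap between them borders two children. By
induction, $\sum W(Q)d(Q)\leq2^j$, summed over the nontrivial clusters of
generation $j$.

Call $s\in X$ {\it tame} if $W(Q)\leq K^{24}$ for every nontrivial cluster $Q$
containing $s$. Any other point lies in a nontrivial cluster of generation at most
$25$ with $W(Q)>K^{24}$. Since $\epsilon\,\#Q\leq2d(Q)$,
\begin{equation}\label{wild}
\epsilon\,\#\{s\in X:s\text{ is not tame}\}\leq CK^{-24}.
\end{equation}

\begin{lemma}\label{cluster}
Let $Q$ be a nontrivial cluster, $d=d(Q)$ and $\kappa\geq K^3$. Suppose
$D(s,d)\leq\kappa$ for all $s\in Q$. For $s$ in a child $Q'$ of $Q$ put
$h(s)=\dist(s,X\setminus Q')$. Then $D(s,h(s))\leq5A^2\kappa$ for all tame $s\in Q$,
with at most $CK^{-24}d/\epsilon$ exceptions.
\end{lemma}

The selection in this proof is in the spirit of Fefferman's trees
\cite{fefferman}. The last step is M.~Riesz's even-power argument for conjugate
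functions, carried out on a Lusin--Privalov sawtooth region; see \cite{zygmund}.

\medskip
\pf Say $r\leq2d$ is {\it void} for $s\in Q$ if no $t\in X$ has
$r/(3K)<|t-s|\leq r$. In that case $X\cap[s-r,s+r]$ has diameter at most
$2r/(3K)<d$ and is at distance at least $2r/3$ from the rest of $X$. So it is a
cluster, and it lies in the child of $Q$ containing $s$. Consequently no
$r\in[h(s),2d]$ is void for $s$.

\medskip
I. {\it Resonant points.} Let $J_0=[\min Q,\min Q+2d)$. Below, $J$ ranges over the
half-open dyadic subintervals of $J_0$ that have length at least $\epsilon$ and
contain a tame point of $Q$. Let $3J$ be the concentric interval three times as
long. Call $\xi\in B$ {\it resonant} for $J$ if $|\sin((t-t')\xi)|\leq\delta$ for all
$t,t'\in X\cap3J$. It is then resonant for the subintervals of $J$ as well. If
$s\in X\cap J$, $|I|\leq2/|J|$ and $I$ contains no point resonant for $J$, then
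\begin{equation}\label{nonres}
\|f_s\|_I\leq CK^2\leq\kappa.
\end{equation}
To see this, cut $I\cap B$ into at most $CK$ intervals of length at most
$\delta/(6|J|)$. On each, $|\sin((t-t')x)|\geq\delta/2$ for some $t,t'\in X\cap3J$.
Now use Lemma~\ref{sine} and \eqref{prod}.

Take the intervals $J$ in order of decreasing length. For each, choose a maximal
set $Z(J)$ of points resonant for $J$ that are more than $1/|J|$ from each other
and from all points of $Z(J')$ with $J'\supsetneq J$. Every point resonant for $J$
is then within $1/|J|$ of a point of $Z(J')$ for some $J'\supset J$.

\medskip
II. {\it Counting.} We show that
\begin{equation}\label{count}
\sum_J|J|\,\#Z(J)\leq CK^{24}d.
\end{equation}
Let $s\in Q$ be tame and let $Z$ be the disjoint union of the $Z(J)$ with $s\in J$.
Take distinct $\xi,\xi'\in Z$ and put $r=1/|\xi-\xi'|$. Both are resonant for the
smaller of their two intervals, say $J$, and $\epsilon\leq r<|J|$. If $t\in X$ and
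$|t-s|\leq r$ then $|\sin((t-s)/r)|\leq2\delta$, so $|t-s|\leq4\delta r$. Hence $r$ is
void for $s$ and $Q^*=X\cap[s-r,s+r]$ is a proper subcluster of $Q$. Either
$Q^*=\{s\}$ and $\epsilon\leq r\leq2\epsilon$, or $Q^*$ is nontrivial and
$d(Q^*)\leq r\leq2\gamma(Q^*)$.

Since $s$ is tame, all distances between distinct points of $Z$ therefore lie in
at most $25$ intervals $[a_i,b_i]$ with $\prod b_i/a_i\leq CK^{24}$. The map
$$
\xi\mapsto\big(\lfloor\xi/a_i\rfloor\bmod(\lceil b_i/a_i\rceil+1)\big)_i
$$
is one-to-one on $Z$, so $\#Z\leq CK^{24}$. The intervals $J$ containing a given
point of $J_0$ are nested, and the smallest contains a tame point of $Q$. Thus
$\sum_J\#Z(J)\chi_J\leq CK^{24}$, and integration gives \eqref{count}.

\medskip
III. {\it Estimates near a chosen point.} Let $\xi\in Z(J)$ and $s\in Q\cap J$, with
$h(s)\leq|J|$. Put $\Gamma_s(u)=\int_\xi^{\xi+u}f_s$. We claim that
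\begin{align}
&|\Gamma_s(u)|\leq2\kappa&&\text{if }|u|\leq1/|J|,\label{top}\\
&|\Gamma_s(u)-\Gamma_s(v)|\leq4\kappa&&\text{if }1/2\leq u/v\leq1\text{ and }
|v|\leq1/h(s).\label{ring}
\end{align}
First, $|\Gamma_s(u)|\leq\kappa$ for $|u|\leq1/(2|J|)$. For $J=J_0$ this holds by
hypothesis. Otherwise it follows from \eqref{nonres} for the dyadic parent of $J$.
Indeed, no point within $1/(2|J|)$ of $\xi$ is resonant for the parent, or $\xi$ would
be within $1/|J|$ of a point of $Z(J')$ with $J'\supsetneq J$.

Next let $h(s)\leq r\leq|J|$. As $r$ is not void, some $t\in X\cap3J$ has
$r/(3K)<|t-s|\leq r$. For $1/(2r)\leq|u|\leq1/r$,
$$
|\sin((t-s)(\xi+u))|\geq|\sin((t-s)u)|-\delta\geq\frac1{12K}-\delta=\delta.
$$
By Lemma~\ref{sine}, $\Gamma_s$ oscillates by at most $7/\delta\leq\kappa$ on each of
the intervals $\pm[1/(2r),1/r]$. These two estimates give \eqref{top} and
\eqref{ring}.

\medskip
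IV. {\it Exceptional points.} Call a tame $s\in Q$ {\it exceptional} if
$D(s,r)>A\kappa$ for some $r=2^{-k}|J_0|\geq2Ah(s)$, $k\geq0$. By \eqref{D}, all other
tame points of $Q$ satisfy $D(s,h(s))\leq5A^2\kappa$.

For exceptional $s$ take the largest such $r$. Then $r<|J_0|$ and
$D(s,r/2)\leq4D(s,2r)\leq4A\kappa$. There is $[a,b]$ with $b-a\leq1/r$ and
$|\int_a^bf_s|>A\kappa$. By \eqref{nonres}, it contains a point resonant for the
dyadic interval of length $r$ containing $s$. So there are $J\ni s$ with $|J|\geq r$
and $\xi\in Z(J)$ within $2/r$ of both $a$ and $b$. Hence $|\Gamma_s(u)|>A\kappa/2$ for
some $|u|\leq2/r$, and $|u|>1/|J|$ by \eqref{top}. With $y_s=1/|u|$,
\begin{equation}\label{ys}
Ah(s)\leq y_s<|J|,\qquad D(s,y_s)\leq4A\kappa.
\end{equation}
Assign $s$ to the triple $(J,\xi,\operatorname{sgn}u)$.

Let $p=864$, so that $A^p=K^{48}$. By \eqref{count}, it remains to show that at most
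$CA^{-p}|J|/\epsilon$ points are assigned to each triple. We treat the positive sign.
The negative sign is reduced to it by replacing $f(x)$ with $\overline{f(-x)}$ and
$\xi$ with $-\xi$.

\medskip
V. {\it A contour integral.} Fix $s_0\in X\cap J$ and define the entire function
$$
U(z)=ie^{-is_0\xi}\int_0^\infty f(\xi+x)e^{-izx}\,dx.
$$
Let $s$ be assigned to $(J,\xi,+)$, and let $y_s\leq y\leq|J|$ and $|t-s|\leq y$. For
$u>0$,
$$
|\Gamma_s(u)-\Gamma_s(1/y)|\leq4\kappa\big(1+|\log_2(uy)|+(uy)^2\big).
$$
For $u\leq A/y$ this follows from \eqref{ring}, as $A/y\leq1/h(s)$. For $u>A/y$ the
left side is at most $uyD(s,y)\leq4\kappa(uy)^2$, by \eqref{ys}. With
$\zeta=y+i(t-s)$, integration by parts gives
$$
U(t-iy)=ie^{i(s-s_0)\xi}\,\zeta\int_0^\infty e^{-\zeta u}\Gamma_s(u)\,du.
$$
Since $|\zeta|\leq2y$ and $\zeta\int_0^\infty e^{-\zeta u}du=1$, we obtain
$$
|U(t-iy)-ie^{i(s-s_0)\xi}\,\Gamma_s(1/y)|\leq C\kappa.
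$$
Now $|\re\Gamma_s|\leq1$ and $|\sin((s-s_0)\xi)|\leq\delta$. So, at these points $t-iy$,
\begin{equation}\label{cone}
|\im U|\leq C\kappa+\delta|U|,\qquad |U|\leq C\kappa\ \text{ if }y=|J|,\qquad
|U|\geq A\kappa/4\ \text{ if }y=y_s.
\end{equation}

By the Vitali covering lemma there is a set $Y$ of assigned points such that the
intervals $[s-2y_s,s+2y_s]$, $s\in Y$, are disjoint and their triples cover all the
assigned points. Let
$$
\eta(t)=\min_{s\in Y}\max(y_s,|t-s|),\qquad O=\{t:\eta(t)<|J|\}\subset3J.
$$
Then $\eta$ is piecewise linear, $|\eta'|\leq1$, and $\eta=y_s$ on $[s-y_s,s+y_s]$ for
$s\in Y$. For $t\in O$, \eqref{cone} applies at $t-i\eta(t)$ and at $t-i|J|$. Cauchy's
theorem, used on each component of $O$, gives
$$
\int_OU(t-i\eta(t))^p(1-i\eta'(t))\,dt=\int_OU(t-i|J|)^p\,dt.
$$
The right side has modulus at most $C\kappa^p|J|$. On the left,
$|\arg(1-i\eta')|\leq\pi/4$. Since $p$ is even and $\delta$ is small, \eqref{cone} shows
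that $|\arg U^p|\leq\pi/8$ wherever $|U|$ exceeds a suitable absolute multiple of
$\kappa$. Hence $|U|^p\leq C\re[U^p(1-i\eta')]+C\kappa^p$ along the curve. Taking real
parts,
$$
\sum_{s\in Y}2y_s(A\kappa/4)^p\leq\int_O|U(t-i\eta(t))|^p\,dt\leq C\kappa^p|J|.
$$
The points of $X$ are at least $\epsilon$ apart and $y_s\geq\epsilon$. So the number of
assigned points is at most $13\sum_Yy_s/\epsilon\leq CA^{-p}|J|/\epsilon$.\qed

\medskip
\noindent{\bf Proof of Lemma~\ref{maximal}:} For a nontrivial cluster let
$\kappa(Q)=K^3W(Q)^{2/3}$. Call $Q$ {\it regular} if $D(s,d(Q))\leq\kappa(Q)$ for all
$s\in Q$. Lemma~\ref{root}, applied to the endpoints of $X$ with $r=1$, and
\eqref{D} show that $X$ is regular.

Apply Lemma~\ref{cluster}, with $\kappa=\kappa(Q)$, to each regular cluster of
generation at most $24$. Discard the exceptions, and the points that are not tame.
In each generation the diameters sum to at most $1$. So, by \eqref{wild}, at most
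$CK^{-24}/\epsilon=C\lambda^{-6/5}/\epsilon$ points are discarded.

Let $s$ be a remaining point. Suppose it lies in a regular cluster $Q$, necessarily
of generation at most $24$, and in the child $Q'$ of $Q$. Then
$D(s,h(s))\leq5A^2\kappa(Q)$. Suppose $Q'$ is nontrivial and put
$q=\gamma(Q')/d(Q')\geq K$. We have $d(Q')\leq h(s)\leq2\gamma(Q')$. Use
Lemma~\ref{root} for the endpoints of $Q'$, with $r=h(s)$, and use \eqref{D} to move
between points of $Q'$. For all $t\in Q'$ this gives
$$
D(t,d(Q'))\leq CA^2q^{1/2}\kappa(Q)\leq q^{2/3}\kappa(Q)=\kappa(Q'),
$$
because $CA^2\leq A^3=K^{1/6}$. So $Q'$ is regular. Descending from $X$ in this way,
we reach a regular $Q$ with $Q'=\{s\}$. Then $h(s)\leq2\epsilon$ and
$$
\|f_s\|=D(s,\epsilon)\leq10A^2\kappa(Q)\leq10A^2K^{19}\leq\lambda.\qed
$$

\end{document}
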